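\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\medskip\noindent{\bf step #1}}

\begin{document}
\title{On self similar Euler flows with decaying tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every small $\gamma>0$ we construct a solution to the three dimensional
self similar Euler equation which is bounded and decays like $|x|^{-\gamma}$.
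It is smooth on each side of a single smooth vortex sheet. In the associated
Euler flow the sheet pinches off to a double cone in finite time, and the
velocity itself blows up like $(T-t)^{-\gamma/(1+\gamma)}$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns exactly self similar singularities of the Euler equations
\begin{equation}\label{euler}
\pa_t{\bf u}+{\bf u}\cdot\nabla{\bf u}+\nabla{\bf p}=0,\qquad
\nabla\cdot{\bf u}=0,\qquad x\in\RR^3,
\end{equation}
for one homogeneous fluid, with no force, no boundary and no surface tension.

\subsection{The self similar problem}
Given $\gamma>-1$, the ansatz
\begin{equation}\label{ansatz}
{\bf u}(t,x)=\frac{1}{(1+\gamma)(T-t)^{\frac{\gamma}{1+\gamma}}}\;
u\Big(\frac{x}{(T-t)^{\frac1{1+\gamma}}}\Big)
\end{equation}
turns \eqref{euler} into
\begin{equation}\label{selfsim}
\gamma u+(x+u)\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0 .
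\end{equation}
The natural tail of $u$ is $|x|^{-\gamma}$. For $\gamma<0$ the profile grows and
${\bf u}$ stays locally bounded. For $\gamma>0$ the profile decays, and if it is
bounded then \eqref{ansatz} is a bounded flow whose velocity becomes infinite at
time $T$.

\medskip\noindent\underline{Sheet profiles.}
Let $\Sigma$ be a smooth surface which separates $\RR^3$ into two regions. We call
$(u,p)$ a \emph{sheet profile} if it is $\mathcal C^\infty$ up to $\Sigma$ from each
side, solves \eqref{selfsim} on each side, $p$ is continuous, and both traces of
$x+u$ are tangent to $\Sigma$. Then \eqref{ansatz} is a weak solution to
\eqref{euler} on all of $\RR^3$ which satisfies the local energy equality, and
$(T-t)^{\frac1{1+\gamma}}\Sigma$ is a material surface.

\subsection{Previous constructions and related problems}\mbox{}

\medskip\noindent{\em Growing profiles.}
Elgindi \cite{El} found $\mathcal C^{1,\alpha}$ solutions to \eqref{selfsim} with
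$\gamma$ close to $-1$. Chen \cite{Ch} and Shao, Wei, Zhang and Zhang \cite{SWZZ}
reached every $\alpha<\frac13$. All these profiles have $\gamma<0$. Blow up from
smooth data is now known through multiscale cascades \cite{OA,ABC,SWZ}. These are
not self similar, and what is shown to blow up is the vorticity. In \cite{ABC} the
velocity is proved to stay bounded.

\medskip\noindent{\em Decaying profiles.}
Rapha\"el and Sa\"id \cite{RS} single out the construction of decaying solutions to
\eqref{selfsim} as a central question. They obtain solutions for a sequence of
exponents $\gamma>2$, see also \cite{Abe}. These are homogeneous, so they are
unbounded at the origin and the flow \eqref{ansatz} does not depend on time. For
$0<\gamma<2$ there is no regular axisymmetric homogeneous solution \cite{Sh}. For
bounded profiles the known results are negative \cite{CS,CIV,HY}. In particular,
under the far field assumptions of \cite{CIV,HY}, a smooth axisymmetric profile
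must have $\gamma<1$.

\medskip\noindent{\em Vortex sheets and pinch off.}
Analytic vortex sheets exist for a short time \cite{SSBF}. In the plane their
evolution is an elliptic problem in space and time, and this has been used to
produce curvature singularities \cite{DR,CO,Wu}. Self similar spiral sheets, which
are singular at their centre at all times, are built in \cite{SWZ2}. Collapse of a
vacuum cavity is proved in \cite{LY}. Formal slender body expansions are a standard
tool in the physics of pinch off \cite{GSRM,EFLS}. A logarithmic drift of an
asymmetric neck, akin to the effect which selects $\gamma$ below, is known for two
viscous fluids \cite{CBEN}.

\subsection{Statement of the result}
We follow the strategy of \cite{RS}: rescale $r$ and $z$ differently, solve the
limiting ode, and bifurcate. Here the limiting object is the radius of a thin jet.

\begin{proposition}[The degenerate neck]\label{propneck}
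For $0<\e\le1$, the solution to
\begin{equation}\label{ode}
RR''+2(R')^2+zR'-R=0,\qquad R(2)=\e,\quad R'(2)=-1
\end{equation}
is global, strictly convex and comparable to $\jz$, and $R''$ is a Schwartz
function. Let $a_0=R^2$ and
\begin{equation}\label{defP}
B(z)=\frac12\int_\RR\sgn(z-s)\log(2|z-s|)\,a_0'''(s)\,ds,\qquad
P=B-a_0''\log(\sqrt2R)-(R')^2 .
\end{equation}
Then
\begin{equation}\label{defg}
g_*(\e):=\frac{\int_\RR R^5R''P'\,dz}{\int_\RR R^5R''\,dz}\longrightarrow\frac12
\quad\text{as }\e\to0 .
\end{equation}
\end{proposition}

The sign of $g_*$ is what produces decay in our main result.

\begin{theorem}[Bounded self similar profiles with decay]\label{thmmain}
There is $\gamma_*>0$ such that for every $0<\gamma<\gamma_*$, equation
\eqref{selfsim} has an axisymmetric sheet profile without swirl with the following
properties.

\smallskip\noindent{\em (i) Structure.} $\Sigma=\{r=\mathcal R(z)\}$ with
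$\mathcal R\in\mathcal C^\infty(\RR)$ positive. The field $u$ is irrotational on
each side, and its jump vanishes nowhere on $\Sigma$.

\smallskip\noindent{\em (ii) Decay.} $|u(x)|\le C_\gamma\jx^{-\gamma}$ on $\RR^3$,
and $p=(-\Delta)^{-1}\pa_i\pa_j(u_iu_j)$.

\smallskip\noindent{\em (iii) Fat tail.} $\mathcal R(z)/|z|$ has positive limits at
$\pm\infty$. As $\lambda\to\infty$, $\lambda^\gamma u(\lambda\,\cdot)$ converges in
$L^2_{\rm loc}$ to a non zero field $u_\infty$, homogeneous of degree $-\gamma$.

\smallskip\noindent Consequently the Euler flow \eqref{ansatz} is bounded and
piecewise smooth for $t<T$, its sheet pinches off to a double cone at time $T$, and
\[
\|{\bf u}(t)\|_{L^\infty}=c\,(T-t)^{-\frac{\gamma}{1+\gamma}},\qquad c>0 .
\]
\end{theorem}

\noindent{\em Comments on the result.}

\medskip\noindent{\em 1. Scope.}
To our knowledge these are the first non trivial solutions to \eqref{selfsim} which
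are bounded and decay. The theorem answers the question of \cite{RS} among piecewise
smooth flows. It does not answer it among smooth flows: $u$ jumps across $\Sigma$,
and that problem stays open. The exponent is small, the energy is only locally
finite, and we make no stability claim.

\medskip\noindent{\em 2. No $\mathcal C^1$ profile without swirl can decay.}
Let $u=o(|x|)$ be a $\mathcal C^1$ axisymmetric profile without swirl and with non
zero vorticity $\omega$. The backward flow of $x+u$ during a time $s$ keeps bounded
sets bounded, multiplies volumes by $e^{-3s}$, and multiplies $\omega_\phi/r$ by
$e^{(2+\gamma)s}$. A small ball on which $\omega\ne0$ is therefore sent into
$\{r\le Ce^{-(2+\gamma)s},\ |z|\le C\}$. Comparing volumes gives $\gamma\le-\frac12$.

\medskip\noindent{\em 3. Selection of the exponent.}
The profile is a jet of aperture $\delta\ll1$ which slides quickly through the
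ambient fluid. At leading order the problem factorizes, in the manner of Bogomolny
\cite{Bo}, through \eqref{ode}, which is the self similar form of a porous medium
equation. At this order $\gamma=0$. The exponent is a non linear eigenvalue fixed by
the next term of the pressure, and we find
\begin{equation}\label{gammadelta}
\gamma=\big(g_*+o(1)\big)\frac{\delta}{\sqrt{\log(1/\delta)}} .
\end{equation}
The two cones have different apertures. The pressure pushes the fluid of the neck
towards the wider one, which is the direction in which it already moves.

\medskip
Section \ref{secneck} derives the limiting equation and proves Proposition
\ref{propneck}. Section \ref{secdn} estimates the potential flows on both sides of a
thin sheet. Section \ref{seclin} inverts the linearized operator uniformly in
$\delta$, by a maximum principle. Section \ref{secbif} proves Theorem \ref{thmmain}.

\subsection*{Notations}
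$(r,\phi,z)$ are cylindrical coordinates, $\jz=\sqrt{1+z^2}$ and
$\nabla^\perp\psi=-\psi_z{\bf e}_r+\psi_r{\bf e}_z$. The class $S^s$ consists of the
smooth functions on $\RR$ with $|f^{(j)}|\le C_j\jz^{s-j}$ for all $j$. We set
\[
L=\log\frac1\delta,\qquad U=\frac1{\delta\sqrt L},\qquad \Theta=U+\jz,\qquad
y=\frac{r^2}{2\delta^2}.
\]
Constants in $\lesssim$ and $O(\cdot)$ do not depend on $\delta$, and $o(1)$ refers
to $\delta\to0$.

\section{The degenerate neck profile}\label{secneck}

\subsection{Front renormalization}
Let
\[
\E=\pa_r^2-\frac1r\pa_r+\pa_z^2=\frac{2y}{\delta^2}\pa_y^2+\pa_z^2,
\qquad\text{so that}\qquad \E(r^2\cdot)=r^2\Delta_{\RR^5}.
\]
If $\E\psi=0$, the field $\delta^2r^{-1}\nabla^\perp\psi$ is divergence free and curl
free. Its axial component $\psi_y$ is then harmonic in $\RR^3$.

\begin{lemma}[Reduction to one equation]\label{lemred}
Let $\gamma<1$, $a=m'>0$ and $\Sigma=\{y=a(z)\}$. Let $\E\psi^\pm=0$ in
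$\{\pm(y-a)>0\}$, with $\psi^-=O(r^2)$ at the axis and
\[
\psi^-=f^-:=3m-za,\qquad \psi^+=f^+:=3m-(z+U)a\qquad\text{on }\Sigma .
\]
Put $w_\pm=\psi^\pm_y|_\Sigma$, $\sigma=\delta^2(a')^2/(2a)$ and
\begin{align}\label{defF}
F(m,\gamma)={}&(1+\sigma)\Big[zw_-+\frac{w_-^2}2-(z+U)w_+-\frac{w_+^2}2\Big]
-\sigma U\Big(z+\frac U2\Big)\\
&-(1-\gamma)\int_0^z\big[(1+\sigma)(w_--w_+)-U\sigma\big].\notag
\end{align}
Assume that $F(m,\gamma)-\gamma Uz$ is constant. Then the fields
\[
{\bf V}^-=x+\frac{\delta^2}r\nabla^\perp\psi^-,\qquad
{\bf V}^+=x+U{\bf e}_z+\frac{\delta^2}r\nabla^\perp\psi^+
\]
are tangent to $\Sigma$, and there is a continuous $q$ such that on each side
\begin{equation}\label{eqV}
{\bf V}\cdot\nabla{\bf V}+\nabla q=(1-\gamma){\bf V},\qquad\nabla\cdot{\bf V}=3 .
\end{equation}
\end{lemma}

Equation \eqref{eqV} is invariant under translations. It is \eqref{selfsim} for
$u={\bf V}-x$ and $p=q+\gamma|x|^2/2$.

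\begin{proof}
Let $v_-=z+w_-$ and $v_+=z+U+w_+$. On $\Sigma$,
\[
{\bf V}^\pm\cdot\nabla(y-a)=2a-\psi^\pm_z-a'v_\pm=2a-(f^\pm)'-a'(v_\pm-w_\pm)=0 .
\]
As $\sigma$ is the squared slope of $\Sigma$, we have
$|{\bf V}^\pm|^2=(1+\sigma)v_\pm^2$ there. Write ${\bf V}^\pm=\nabla\Phi^\pm$. Then
$q^\pm=(1-\gamma)\Phi^\pm-|{\bf V}^\pm|^2/2$ solves \eqref{eqV}. With
$\Gamma=(\Phi^--\Phi^+)|_\Sigma$, continuity of $q$ reads
\begin{equation}\label{bernoulli}
\tfrac12(1+\sigma)(v_-^2-v_+^2)=(1-\gamma)\Gamma,\qquad\text{where}\quad
\Gamma'=(1+\sigma)(v_--v_+).
\end{equation}
The difference of the two sides is $F-\gamma Uz-U^2/2-(1-\gamma)\Gamma(0)$, and
$\Gamma(0)$ is at our disposal.
\end{proof}

We shall see that $w_-\approx f^-/a$ and $Uw_+\approx-a''$ for small $\delta$. The
limit of $F$ is thus
\[
F_0(m)=a''+\frac{V^2}2-\int_0^zV,\qquad V=\frac{3m}a .
\]
For any $m$, write $a=R^2$ and $V=z+2R'+e$. The identity $(R^2V)'=3R^2$ gives
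$a''=2R-2zR'-2(R')^2-2R'e-Re'$, and hence the factorization
\begin{equation}\label{factor}
F_0(m)=-Re'+ze-\int_0^ze+\frac{e^2}2+2R(0).
\end{equation}
From now on $R$ solves \eqref{ode}, and
\[
a_0=R^2,\qquad m_0=\int_2^zR^2,\qquad V=z+2R' .
\]
By \eqref{ode}, $(R^2V)'=3R^2$ and $V(2)=0$. So $V=3m_0/a_0$, $e=0$, and $F_0(m_0)$
is constant.

\subsection{Proof of Proposition \ref{propneck}}\mbox{}

\step1 Global existence.
Differentiating \eqref{ode} gives $RR'''+(5R'+z)R''=0$, and $R''(2)=1$. On the
maximal interval where $R>0$ we therefore have
\begin{equation}\label{defphi}
\varphi:=\frac{R^5R''}{\e^3}=\e^2\exp\Big(-\int_2^z\frac{s\,ds}{R}\Big)
=R^2\exp\Big(-\int_2^z\frac VR\Big)>0 .
\end{equation}
For $z\le2$, convexity gives $R'\le-1$. Hence
$\int_z^2s/R\le2\int_z^2|R'|/R=2\log(R/\e)$ and
$R''\le\e^3/R^3\le\e^3(\e+2-z)^{-3}$. So the solution is global to the left, with
\begin{equation}\label{left}
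-1-\frac\e2\le R'\le-1\qquad\text{for }z\le2 .
\end{equation}
The function $Q=R-zR'=2(R')^2+RR''$ is positive, and $Q'=-zR''$, so
$0<Q\le R(0)\le4$. Thus $R'$ and $a_0''=2(Q-(R')^2)$ are bounded uniformly in $\e$.
Moreover $R/z$ decreases for $z>0$, so
\begin{equation}\label{right}
R\le\frac{\e z}2,\qquad z-2\le V\le z+3\qquad\text{for }z\ge2 .
\end{equation}
There $R^2=3m_0/V$ cannot reach zero, and $m_0'/m_0=3/V\ge3/(z+3)$ shows that
$R\ge c_\e z$. Hence $R$ is global and comparable to $\jz$. By \eqref{defphi}, $R''$
decays exponentially with all its derivatives. In particular $R-k_\pm|z|\in S^0$ near
$\pm\infty$ for some $k_\pm>0$, the function $a_0'''$ is Schwartz, and $P\in S^{1/2}$.

\step2 The limit $\e\to0$.
By \eqref{left} and \eqref{right}, $R\to(2-z)_+$ locally uniformly, and
$a_0''\to2\cdot{\bf 1}_{z<2}$ weakly-$*$ in $L^\infty$. On $z<2$ we also have
$a_0''\to2$ and $R'\to-1$ pointwise, and
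\[
\frac{1-\e^3/R^3}{1+\e/2}\le-\frac VR=\frac3{R^3}\int_z^2R^2\le1 .
\]
On $z>2$ we have $V/R\ge2(z-2)/(\e z)$. Hence $\varphi/R^2\le Ce^{-|z|/2}$ uniformly
in $\e$, and $\varphi/R^2\to e^{z-2}{\bf 1}_{z<2}$ almost everywhere. Now
$\varphi'=-z\varphi/R$ and $\varphi''=(z^2-Q)\varphi/R^2$. So $\varphi$ and these two
derivatives converge almost everywhere, under the bound $C\jz^2e^{-|z|/2}$, to
\[
\varphi_0=(2-z)_+^2e^{z-2}
\]
and its derivatives. Note that $\int\varphi_0=2$ and $\int\varphi_0/(2-z)=1$. We must
show that $-\int\varphi'P\to1$.

Since $\varphi'\log R=-z(\varphi/R^2)R\log R$, dominated convergence gives
\[
\int\varphi'\big[a_0''\log(\sqrt2R)+(R')^2\big]\longrightarrow
2\int_{-\infty}^2\varphi_0'\log(2-z)\,dz=2 .
\]
Let $I(s)=\int\sgn(z-s)\log(2|z-s|)\varphi'(z)\,dz$, and let $I_0$ be the same
integral for $\varphi_0$. Both vanish at $\pm\infty$ because $\int\varphi'=0$. The
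derivative $I'$ is obtained by replacing $\varphi'$ with $\varphi''$. As
$\int\varphi''=\int z\varphi''=0$, we get $|I'(s)|\le C\langle s\rangle^{-2}$ uniformly
in $\e$, and $I'\to I_0'$ in $L^1$. Therefore
\[
-\int\varphi'B=\frac12\int a_0''I'\longrightarrow I_0(2)
=-\int_{-\infty}^2\varphi_0'\log(2(2-z))\,dz=-1 .
\]
The sum is $1$, which proves \eqref{defg}. \qed

\medskip
We fix once and for all $\e>0$ such that $g_*=g_*(\e)>0$.

\subsection{The limiting linearized operator}
Let $\mu_\pm=\chi_0(\pm z)z^3$, where $\chi_0$ is smooth, vanishes for $z\le1$ and
equals $1$ for $z\ge2$. Let
\[
\mathcal S=\{\mu\in S^{5/2}:\mu(0)=0\}\oplus\RR\mu_+\oplus\RR\mu_- .
\]
For $\mu\in\mathcal S$ and $h=\mu'$ we have $h\in S^2$ and $3\mu-zh\in S^{5/2}$. The
derivative of $F_0$ at $m_0$ is
\[
\cL_0\mu=h''+V\nu-\int_0^z\nu,\qquad \nu=\frac{3\mu-Vh}{a_0}.
\]

\begin{lemma}[Resolvent of $\cL_0$]\label{lemL0}
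There is a continuous linear map $f\in S^{3/2}\mapsto(\mu,b,g)\in\mathcal S\times\RR^2$
such that
\[
\cL_0\mu-b-gz=f,\qquad g=-\frac{\int\varphi f'}{\int\varphi}.
\]
\end{lemma}

\begin{proof}
We use the following fact on a half line. Let $J'+cJ\in S^s$, where $c\in S^0$ has a
non zero limit, and let $J$ have polynomial growth. Then $J\in S^s$. Indeed Duhamel's
formula gives $|J|\le C\jz^s$, and one differentiates the equation and inducts. If
the homogeneous solution decays, the growth assumption is automatic.

By \eqref{factor}, $\cL_0\mu=-Re'+ze-\int_0^ze+{\rm const}$, where now
$e=\nu-(h/R)'$, that is
\begin{equation}\label{eqmu}
R\mu''+(z+R')\mu'-3\mu=-R^2e .
\end{equation}
After one differentiation, the equation to solve is $-(\varphi Re')'=\varphi(f'+g)$.
For the stated $g$, the solution $Re'=\varphi^{-1}\int_z^\infty\varphi(f'+g)$ has
polynomial growth at both ends. Hence $Re'\in S^{1/2}$, and taking $e(0)=0$ gives
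$e\in S^{1/2}$.

Solve \eqref{eqmu} with $\mu(0)=\mu'(0)=0$. The relation $3m/m'=z+2(\sqrt{m'})'$ is
invariant under $m\mapsto\lambda^5m(z/\lambda)$, so $\Lambda=5m_0-za_0$ solves the
homogeneous equation. Near $\pm\infty$ we have $\Lambda-\frac23k_\pm^2z^3\in S^2$, and
$J=(\mu/\Lambda)'$ satisfies
\[
J'+\Big(\frac{z+R'}R+\frac{2\Lambda'}\Lambda\Big)J=-\frac{Re}\Lambda\in S^{-3/2}.
\]
The coefficient tends to $\pm1/k_\pm$, so the homogeneous solution decays and
$J\in S^{-3/2}$. Hence $\mu\in\mathcal S$. The value at $z=0$ determines $b$.
\end{proof}

\section{Potential flows near a thin sheet}\label{secdn}

\subsection{Norms and barriers}
In this section $t=r/\jz$. On $\Sigma_0=\{y=a_0\}$, $t$ is comparable to $\delta$. We
first close the exterior by a wall $\{t=t_0\}$, with $t_0$ a small constant:
\[
\Omega^-=\{y<a_0\},\qquad\Omega^+=\{y>a_0,\ t<t_0\}.
\]
For a function on $\RR$, let
\[
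\|f\|_{k,s}=\sup_{z_0}\,\langle z_0\rangle^{-s}
\big\|f(z_0+\delta\langle z_0\rangle\,\cdot)\big\|_{\mathcal C^{k,1/2}([-1,1])},
\qquad |f|_s=\sum_{j=0}^2\|f^{(j)}\|_{0,s-j}.
\]
For a function on $\Omega^\pm$, we define $\|\psi\|_{k,s}$ in the same way on the
\emph{collar} $\Omega^\pm\cap\{a_0/2<y<2a_0\}$, in the variables
\[
Y=\frac y{\langle z_0\rangle^2},\qquad \xi=\frac{z-z_0}{\delta\langle z_0\rangle}.
\]
Weights add under products, and
$\|\psi_y\|_{k-1,s-2}+\delta\|\psi_z\|_{k-1,s-1}\lesssim\|\psi\|_{k,s}$. In these
variables $\delta^2\langle z_0\rangle^2\E=2Y\pa_Y^2+\pa_\xi^2$, and $\Sigma_0$ is a
graph with uniformly bounded derivatives. So the interior and boundary Schauder
estimates \cite{GT} hold on the collar, and on any fixed enlargement of it, uniformly
in $\delta$ and $z_0$.

For $|s|\le5$,
\[
\E\big(\jz^s\fb(t)\big)=\jz^{s-2}\Big[\fb''-\frac{\fb'}t
+O\big(|\fb|+t|\fb'|+t^2|\fb''|\big)\Big].
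\]
If $t_0$ is small, this gives the following barriers on $0<t\le t_0$:
\begin{equation}\label{barriers}
\begin{array}{c|cccc}
\fb&\fb_0=1+t+\frac t{t+\delta}&\fb_1=t&\fb_2=t^2\log\frac1t&\fb_3=t^2-t^3\\[2pt]\hline
-\jz^{2-s}\E(\jz^s\fb)\gtrsim&\frac1t+\frac\delta{t(t+\delta)^2}&\frac1t&1&t
\rule{0pt}{13pt}
\end{array}
\end{equation}
Likewise $\jz^s(2t_0^2-t^2)$ is superharmonic in $\RR^3$ for $t\le t_0$. Adding a
small multiple of a barrier with $s=5$ shows that the maximum principle holds in
$\Omega^\pm$, for $\E$ and for $\Delta_{\RR^3}$, among functions which are
$O(\jz^{9/2})$. For $\E$ in $\Omega^-$ the axis counts as a boundary. By exhaustion
the Dirichlet problems are uniquely solvable in this class. In $\Omega^-$ one solves
for $\psi/r^2$ in $\RR^5$.

Let $E^\pm f$ be the solution to $\E\psi=0$ in $\Omega^\pm$ which equals $f$ on
$\Sigma_0$ and vanishes on the wall or the axis. Let $\mathcal G^\pm G$ be the solution
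to $\E\psi=G$ with zero boundary values. We set
\[
N^\pm f=\pa_yE^\pm f|_{\Sigma_0}.
\]

\subsection{Estimates on the reference surface}

\begin{lemma}[Dirichlet to Neumann estimates]\label{lemdn}
Let $|s|\le9/2$.

\smallskip\noindent{\em (i)} $\|E^\pm f\|_{2,s}\lesssim\|f\|_{2,s}$. If $G$ is supported
in the collar, $\|\mathcal G^\pm G\|_{2,s}\lesssim\delta^2\|G\|_{0,s-2}$. The same
bounds hold for the suprema of $\jz^{-s}|E^\pm f|$ and $\jz^{-s}|\mathcal G^\pm G|$ over
$\Omega^\pm$.

\smallskip\noindent{\em (ii)} For every $k$, uniformly for $f$ in bounded subsets of $S^s$,
\[
\|\pa_yE^-f-f/a_0\|_{k,s-2}+\|\pa_yE^+f-U^{-2}f''\|_{k,s-2}\lesssim\delta^2 .
\]
{\em (iii)} $\|N^-f-f/a_0\|_{1,s-2}\lesssim\delta^2|f|_s$ and
$\|N^+f\|_{1,s-2}\lesssim\delta^2L|f|_s$.

\smallskip\noindent{\em (iv)} For $c\in S^j$ with $j\in\{0,1\}$,
$\|N^\pm(ch)-cN^\pm h\|_{1,j-1/2}\lesssim\delta\|h\|_{2,3/2}$.

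\smallskip\noindent{\em (v)}
$\delta^2\|f''\|_{0,s-2}\lesssim\|\pa_yE^+f\|_{1,s-2}
\lesssim\|N^+f\|_{1,s-2}+\delta^2\|f\|_{2,s}$.
\end{lemma}

\begin{proof}
In (i)--(iv) we give the pointwise bound. Schauder estimates then give the norm.

(i) Use $\fb_0$. Its entry in \eqref{barriers} is $\gtrsim\delta^{-2}$ in $\Omega^-$ and
on the collars.

(ii), (iii) in $\Omega^-$. The function $E^-f-yf/a_0$ has zero boundary values and
source $-y(f/a_0)''=O(\jz^{s-2}|f|_s)$. By $\fb_0$ it is $O(\delta^2\jz^s|f|_s)$.

(iii) in $\Omega^+$. The function $E^+f-f$ vanishes on $\Sigma_0$, has source $-f''$, and
is $O(\jz^s|f|_s)$ on the wall. By $\fb_2$ it is $O(\delta^2L\jz^s|f|_s)$ near $\Sigma_0$.

(ii) in $\Omega^+$. Let $[\,\cdot\,]$ denote a function minus its value on $\Sigma_0$ at
the same $z$, and put
\[
\psi_1=f+\tfrac12f''\big[r^2\log\tfrac1t\big].
\]
The two terms $\pm f''$ in $\E\psi_1$ cancel, so
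$\E\psi_1=O(t^2\log\frac1t\,\jz^{s-2})$. By $\fb_3$,
\begin{equation}\label{twoterm}
|E^+f-\psi_1|\lesssim t^2\jz^s .
\end{equation}
On the collar, $\pa_y\psi_1=\delta^2f''\big(L+\log(\jz/\sqrt{2y})-\frac12\big)$, and
$\delta^2L=U^{-2}$.

(iv) Gradient estimates on balls of radius comparable to $r$ give
$|\pa_zE^\pm h|\lesssim t^{-1}\jz^{1/2}\|h\|_{2,3/2}$. So $E^\pm(ch)-cE^\pm h$ has zero
boundary values and source $O(t^{-1}\jz^{j-1/2}\|h\|_{2,3/2})$. Use $\fb_1$.

(v) Let $\psi=E^+f$. The function $\psi_y=\delta^2\psi_r/r$ is harmonic in $\RR^3$. It
equals $N^+f$ on $\Sigma_0$ and is $O(\delta^2\jz^{s-2}\|f\|_{2,s})$ on the wall. The
maximum principle and the $\mathcal C^{1,1/2}$ boundary estimate give the second
inequality. For the first, note that on $\Sigma_0$
\[
f''=\psi_{zz}+2a_0'\psi_{yz}+(a_0')^2\psi_{yy}+a_0''\psi_y,\qquad
\psi_{zz}=-2\delta^{-2}y\psi_{yy}.\qedhere
\]
\end{proof}

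\subsection{Moving the surface and removing the wall}

\begin{lemma}[Dependence on the surface]\label{lemmove}
There is $\eta>0$, independent of $\delta$, such that the operators $N^\pm[a]$ of the
surface $\{y=a\}$ extend holomorphically to complex $a$ with
$\|a-a_0\|_{2,2}<\eta$, and for $|s|\le9/2$
\begin{equation}\label{movebound}
\|N^\pm[a]f\|_{1,s-2}\lesssim\|\pa_yE^\pm f\|_{1,s-2}.
\end{equation}
For $f\in S^2$, the derivative of $a\mapsto N^\pm[a]f$ at $a_0$ in the direction $h$ is
\begin{equation}\label{shape}
h\,\pa_y^2E^\pm f|_{\Sigma_0}-N^\pm(hN^\pm f).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in\mathcal C_c^\infty(\frac12,2)$ equal $1$ near $1$. Put
$\theta=\chi(y/a_0)(a-a_0)$ and $\tilde\psi(y,z)=\psi(y+\theta,z)$. This replaces $\pa_y$
by $(1+\theta_y)^{-1}\pa_y$ and $\pa_z$ by $\pa_z-\theta_z(1+\theta_y)^{-1}\pa_y$. Every
new term carries a $y$ derivative of $\tilde\psi$. So $\E\psi=0$ becomes
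$\E\tilde\psi=\mathcal P_a\tilde\psi_y$, where $\mathcal P_a$ is a first order operator,
supported in the collar and holomorphic in $a$, with
\[
\delta^2\|\mathcal P_aW\|_{0,s-2}\lesssim\|a-a_0\|_{2,2}\|W\|_{1,s-2}.
\]
Thus $\tilde\psi=E^\pm f+\mathcal G^\pm\mathcal P_aW$, where $W=\tilde\psi_y$ solves
$W=\pa_yE^\pm f+\pa_y\mathcal G^\pm\mathcal P_aW$. By Lemma \ref{lemdn}(i) the Neumann
series converges for small $\eta$. Since $N^\pm[a]f=W|_{\Sigma_0}$, we get holomorphy
and \eqref{movebound}. Finally, let a dot denote the derivative at $a_0$ in the
direction $h$. Then $\dot{\tilde\psi}-\dot\theta\,\pa_yE^\pm f$ is annihilated by $\E$
and has trace $-hN^\pm f$ on $\Sigma_0$. This is \eqref{shape}.
\end{proof}

\begin{lemma}[The full exterior]\label{lemwall}
Let $a$ be real and as in Lemma \ref{lemmove}, and let $\|f\|_{2,5/2}<\infty$. There is a
solution to $\E\psi=0$ in all of $\{y>a\}$, with trace $f$, such that
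\[
|\psi|\lesssim\jx^{5/2}\|f\|_{2,5/2},\qquad
\psi_y|_{y=a}=N^+[a]f+\delta^2Z[a]f,\qquad \|Z[a]f\|_{1,1/2}\lesssim\|f\|_{2,5/2}.
\]
The linear operator $Z[a]$ extends holomorphically in $a$ with the same bound.
\end{lemma}

\begin{proof}
Let $\|f_1\|_{2,5/2}\le1$, and let $\psi_{\rm w}$ be the extension of $f_1$ from $\{y=a\}$
which vanishes on the wall. Let $\zeta(t)$ be a cut off equal to $1$ for $t\le t_0/4$ and
to $0$ for $t\ge t_0/2$. Then $G=r^{-2}\E(\zeta\psi_{\rm w})$ is supported in
$t_0/4\le t\le t_0/2$, and $|G|\lesssim\jx^{-3/2}$. The function
\[
n(x)=\frac1{8\pi^2}\int_{\RR^5}\big(|x-x'|^{-3}-|x'|^{-3}\big)G(x')\,dx'
\]
solves $\Delta_{\RR^5}n=-G$ and is $O(\jx^{1/2})$. It is harmonic and axisymmetric for
$t<t_0/4$. So it extends holomorphically in $r^2$ to $|r^2|\le c\jz^2$, where
$|\pa_z^jn|\le C_j\jz^{1/2-j}$. Hence $\psi=\zeta\psi_{\rm w}+2\delta^2y\,n$ solves
$\E\psi=0$. On $\{y=a\}$ the second term is $O(\delta^2)$ in $\|\cdot\|_{2,5/2}$, its $y$
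derivative is $O(\delta^2)$ in $\|\cdot\|_{1,1/2}$, and both are holomorphic in $a$. The
map $f_1\mapsto\psi|_{y=a}$ is therefore ${\rm Id}+O(\delta^2)$, and we invert it.
\end{proof}

\subsection{The second term of the exterior flow}

\begin{lemma}[Slender body expansion]\label{lemsecond}
There are bounded constants $c_\delta$ such that, in $\|\cdot\|_{1,3/2}$,
\[
\delta^{-2}N^+a_0+Z[a_0]a_0=La_0''-a_0''\log(\sqrt2R)+B+c_\delta+o(1).
\]
\end{lemma}

\begin{proof}
It suffices to show that every sequence $\delta\to0$ has a subsequence along which the
expansion holds with some fixed constant $c$.

\step1 The limit off the axis.
Let $\psi_\delta$ be the solution of Lemma \ref{lemwall} for $a=f=a_0$, and let $\psi_1$
be as in \eqref{twoterm} with $f=a_0$. The proof of \eqref{twoterm} only used a bound on
the wall, so
\begin{equation}\label{unif}
|\psi_\delta-\psi_1|\lesssim t^2\jz^{5/2}\qquad\text{in }\Omega^+ .
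\end{equation}
Along a subsequence, $\psi_\delta\to\Psi_*$ locally uniformly in $r>0$. We have
$\E\Psi_*=0$, $|\Psi_*|\lesssim\jx^{5/2}$, and
$|\Psi_*-a_0|\lesssim t^2\log\frac1t\,\jz^{5/2}$ for $t\le t_0$.

Let $\bar c=\frac12(a_0''(+\infty)+a_0''(-\infty))$ and
\[
H=\frac12\int_\RR\operatorname{arsinh}\Big(\frac{z-s}r\Big)a_0'''(s)\,ds-\bar c\log r,
\qquad\Psi=a_0+\int_0^rH(\rho,z)\rho\,d\rho .
\]
The function $H$ is harmonic in $\RR^3$ off the axis, and
$|H|\lesssim\log(2+|x|)+|\log r|$. As $r\to0$, locally uniformly in $z$,
\[
H=a_0''\log\tfrac1r+B+o(1),\qquad rH_r\to-a_0'' .
\]
Therefore $\E\Psi=rH_r+a_0''-\int_0^r(\rho H_\rho)_\rho\,d\rho=0$. So $(\Psi_*-\Psi)/r^2$
is harmonic in $\RR^5$ off the axis. Its singularity there is at most logarithmic, hence
removable. Its absolute averages over large balls grow sublinearly, so it is a constant
$c/2$.

\step2 Back to the sheet. Put
\[
\psi_2=a_0+\Big[\frac{r^2}2\Big(a_0''\big(\log\tfrac1r+\tfrac12\big)+B+c\Big)\Big].
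\]
Then $\psi_\delta-\psi_2=0$ on $\Sigma_0$ and
$\E\psi_2=O(t^2\log\frac1t\,\jz^{1/2})$. Use step 1 for bounded $z$, and use
\eqref{unif} and $|\psi_1-\psi_2|\lesssim t^2\jz^{5/2}$ for large $z$. This gives
\[
\lim_{t_1\to0}\ \limsup_{\delta\to0}\ \sup_{t=t_1}
\frac{|\psi_\delta-\psi_2|}{t_1^2\jz^{7/2}}=0 .
\]
On $t\le t_1$ the source is $O(t_1\log\frac1{t_1})\,t\jz^{3/2}$. The barrier
$\jz^{7/2}\fb_3$ on this region and Schauder estimates now give
$\|\psi_\delta-\psi_2\|_{2,7/2}=o(\delta^2)$. It remains to note that
$\pa_y\psi_2=\delta^2(a_0''\log\frac1r+B+c)$, and that $r=\sqrt2\delta R$ on $\Sigma_0$.
\end{proof}

\section{The linearized operator}\label{seclin}

\subsection{Functional setting}
Let $\mathcal Y$ be the space with norm $\|\cdot\|_{1,3/2}$. Let $X_0$ be the space of
functions $\mu=\int_0^zh$ with finite norm
\[
\|\mu\|_X=\|h\|_{2,3/2}+U^2\|N^+h\|_{1,3/2},
\]
and let $X=X_0\oplus\RR\mu_+\oplus\RR\mu_-$ with the sum norm. The last two directions
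change the apertures of the cones. By Lemma \ref{lemdn}(ii), bounded subsets of
$\mathcal S$ are uniformly bounded in $X$. We use that $\|\Theta f\|_{1,3/2}$ is
comparable to $U\|f\|_{1,3/2}+\|f\|_{1,1/2}$.

\begin{lemma}[Bounds in $X_0$]\label{lemX}
Let $\mu\in X_0$ with $\|\mu\|_X\le1$, and let $h=\mu'$. Then
\begin{gather}
\|\Theta^2N^+h\|_{1,3/2}+\|\Theta\,\delta h'\|_{1,3/2}\lesssim1,\label{X1}\\
\|\Theta D\|_{1,3/2}\lesssim\delta^{1/2}L,\qquad\text{where }
D=N^+\big(3\mu-(z+U)h\big)+(z+U)N^+h.\label{X2}
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from the definition and Lemma \ref{lemdn}(i). Lemma
\ref{lemdn}(v) with $s=\frac72$ gives $\|h''\|_{0,3/2}\lesssim L$, and interpolation gives
$|h'|\lesssim\sqrt L\jz^{3/2}$. So for $|z|\le U$ the rescaled $\mathcal C^{1,1/2}$ norm of
$h'$ at $z$ is $\lesssim(\sqrt L+\delta L\jz)\jz^{3/2}\lesssim\jz^{3/2}/(\delta U)$. For
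$|z|\ge U$ use $\|\delta h'\|_{1,1/2}\lesssim1$. This proves \eqref{X1}.

Next, $D=3N^+\mu-(N^+(zh)-zN^+h)$. Since $|\mu|_{5/2}\lesssim\delta^{-1}$, Lemma
\ref{lemdn}(iii), (iv) give $\|D\|_{1,1/2}\lesssim\delta L$. Since
$|\mu|_{9/2}+|zh|_{9/2}\lesssim L$, Lemma \ref{lemdn}(iii) also gives
$\|D\|_{1,5/2}\lesssim\delta^2L^2$. Hence $\|D\|_{1,3/2}\lesssim(\delta L)^{3/2}$, and
\eqref{X2} follows.
\end{proof}

For $m=m_0+\mu$ we define $F$ by \eqref{defF}, with
\[
w_-=N^-[a]f^-,\qquad w_+=N^+[a]f^++\delta^2Z[a]f^+ .
\]
The exponent $\gamma=g/U$ is an unknown. We set
\[
\F(\mu,b,g)=F(m_0+\mu,g/U)-b_\delta-b-gz,\qquad b_\delta=F(m_0,0)|_{z=0}-\frac{P(0)}L .
\]

\begin{lemma}[Size and residual]\label{lemF}
The map $\F$ is holomorphic and uniformly bounded, with values in $\mathcal Y$, on a ball
of the complexification of $X\times\RR^2$ whose radius does not depend on $\delta$. On
this ball
\begin{equation}\label{wbounds}
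\|w_-\|_{1,1/2}+\|\Theta w_+\|_{1,3/2}+\|U\Theta\sigma\|_{1,1}\lesssim1 .
\end{equation}
Moreover $L\,\F(0)\to P$ in $\mathcal Y$.
\end{lemma}

\begin{proof}
\step1 Bounds. We have $3m_0-za_0=2R^2R'\in S^2$, and $3\mu_\pm-z\mu_\pm'$ has compact
support. So $\|f^-\|_{2,5/2}\lesssim1$ and $\|f^+\|_{2,5/2}\lesssim U$. The bound on $w_-$
follows from \eqref{movebound}.

The part of $f^+$ which comes from $m_0$ and $\mu_\pm$ is $U$ times a bounded element of
$S^2$. Its image by $N^+$ is $O(1/U)$ in $\|\cdot\|_{1,0}$, by Lemma \ref{lemdn}(ii).
Together with Lemma \ref{lemX}, this gives $\|\Theta N^+f^+\|_{1,3/2}\lesssim1$. Now apply
\eqref{movebound} and Lemma \ref{lemdn}(v) with $s=\frac52$ and $s=\frac72$. Since
$\delta^2U=1/(LU)$, we obtain
\begin{equation}\label{Zsmall}
\|\Theta N^+[a]f^+\|_{1,3/2}\lesssim1,\qquad
\|\Theta\,\delta^2Z[a]f^+\|_{1,3/2}\lesssim L^{-1}.
\end{equation}
Write $a'=c+h'$, with $c$ bounded in $S^1$ and $h$ coming from $X_0$. Then
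\begin{equation}\label{sigma}
U\Theta\sigma=\frac1{2a}\Big[\frac{\Theta}{LU}c^2+\frac{2c}{\sqrt L}(\Theta\delta h')
+\frac U\Theta(\Theta\delta h')^2\Big].
\end{equation}
So \eqref{X1} completes the proof of \eqref{wbounds}. Each term of \eqref{defF} is now
bounded in $\mathcal Y$. Holomorphy comes from Lemmas \ref{lemmove} and \ref{lemwall}.

\step2 Residual. At $m_0$, Lemmas \ref{lemdn}(ii) and \ref{lemsecond} give
\[
\|w_--(V-z)\|_{2,0}\lesssim\delta^2,\qquad\|w_+\|_{1,1/2}\lesssim U^{-1},
\]
\[
-Uw_+=a_0''+\frac1L\big(B-a_0''\log(\sqrt2R)+c_\delta+o(1)\big)\quad\text{in }\mathcal Y .
\]
Also $\sigma=2\delta^2(R')^2$, so $\sigma U^2/2=(R')^2/L$. All the other terms of
\eqref{defF} which contain $w_+$ or $\sigma$ are $O(1/U)$ in $\mathcal Y$. Hence
$F(m_0,0)=F_0(m_0)+L^{-1}(P+c_\delta+o(1))$, and $F_0(m_0)$ is constant.
\end{proof}

\subsection{Structure of the derivative}
Let $\cL=D_\mu\F(0)$. For $h=\mu'$, define
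\[
\M h=V^2N^-h-(z+U)^2N^+h,\qquad
\mathcal K\mu=\frac{3V\mu}{a_0}-\int_0^z\Big[\frac{3\mu}{a_0}-VN^-h+(z+U)N^+h\Big].
\]
By \eqref{X1}, for $\mu\in X_0$,
\begin{equation}\label{Kbound}
\|\mathcal K\mu\|_{1,3/2}+\|(\mathcal K\mu)'\|_{1,1/2}\lesssim\|\mu\|_X .
\end{equation}

\begin{lemma}[Two expansions of $\cL$]\label{lemL}
The following hold in $\mathcal Y$.

\smallskip\noindent{\em (i)} $\cL\mu=-\M h+\mathcal K\mu+o(1)\|\mu\|_X$ for $\mu\in X_0$.

\smallskip\noindent{\em (ii)} $\cL\mu=\cL_0\mu+o(1)$, uniformly on bounded subsets of
$\mathcal S$.
\end{lemma}

\begin{proof}
A dot denotes the derivative at $m_0$ in the direction $\mu$, with $\|\mu\|_X\lesssim1$.
All other quantities are taken at $m_0$. By \eqref{sigma},
$\|U\Theta\dot\sigma\|_{1,1}\lesssim L^{-1/2}$. By Cauchy's estimate, $\dot w_\pm$ obey the
bounds \eqref{wbounds}. With step 2 above, we get
\begin{equation}\label{Ldot}
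\cL\mu=V\dot w_--(z+U)\dot w_+-\int_0^z(\dot w_--\dot w_+)+o(1).
\end{equation}
We may therefore neglect errors in $\dot w_-$ which are $o(1)$ in $\|\cdot\|_{1,1/2}$, and
errors in $\dot w_+$ which are $o(1)$ in $\|\Theta\,\cdot\|_{1,3/2}$. We write $\simeq$ for
equality up to such errors.

The derivative of the $Z$ term is negligible, by \eqref{Zsmall} and Cauchy's estimate. In
\eqref{shape}, Lemma \ref{lemdn}(ii) gives
\[
\|\pa_y^2E^-f^-\|_{1,-2}\lesssim\delta^2,\qquad
\|\pa_y^2E^+f^+\|_{1,-2}+\Big\|N^+f^+-\frac cU\Big\|_{2,0}\lesssim\frac1{LU},
\]
where $c=(f^+)''/U$ is bounded in $S^0$. Hence
\[
\dot w_-\simeq N^-(3\mu-Vh),\qquad
\dot w_+\simeq N^+\big(3\mu-(z+U)h\big)-U^{-1}N^+(ch).
\]

Let $\mu\in X_0$. Lemma \ref{lemdn}(iii), (iv) and $|\mu|_{5/2}\lesssim\delta^{-1}$ give
$\dot w_-\simeq3\mu/a_0-VN^-h$. The term $U^{-1}N^+(ch)$ is negligible by Lemma
\ref{lemdn}(iv) and \eqref{X1}. So $\dot w_+\simeq-(z+U)N^+h$ by \eqref{X2}. Inserting this
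in \eqref{Ldot} proves (i).

Let $\mu\in\mathcal S$. Then $3\mu-Vh$ and $3\mu-zh$ lie in $S^{5/2}$, and $h\in S^2$. Lemma
\ref{lemdn}(ii) gives $\dot w_-\simeq\nu$ and $\dot w_+\simeq-h''/U$. Inserting this in
\eqref{Ldot} proves (ii).
\end{proof}

\subsection{The resolvent}
Each coefficient of $\M$ vanishes at one point, which corresponds to the stagnation circle
of one of the two flows. These points are distinct, and this makes $\M$ elliptic.

\begin{lemma}[Inversion of $\M$]\label{lemM}
The map $\mu\mapsto\M\mu'$ is an isomorphism from $X_0$ onto $\mathcal Y$, with uniformly
bounded inverse.
\end{lemma}

\begin{proof}
\step1 Maximum principle.
If $h\le0$ and $h(z_0)=0$, then $E^\pm h\le0$. So $N^-h(z_0)\ge0\ge N^+h(z_0)$, and
$\M h(z_0)\ge0$.

The function $V^2/a_0$ vanishes only at $z=2$ and has positive limits at $\pm\infty$. Take
$\zeta\in\mathcal C_c^\infty$ with $\zeta''=-1$ near $2$. For $s\in\{\frac32,\frac74\}$ let
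$h_s=\jz^s+C_1\zeta+C_2$. Choose $C_1$ large and then $C_2$ large. Then
$h_s\gtrsim\jz^s$ and $V^2h_s/a_0-h_s''\gtrsim\jz^s$. By Lemma \ref{lemdn}(ii),
\[
\M h_s=\frac{V^2}{a_0}h_s-h_s''+o(1)\jz^s\gtrsim\jz^s .
\]
Let $\|h\|_{2,3/2}<\infty$, and let $\bar h=h_{3/2}+\tau h_{7/4}$ with $\tau>0$. If
$\lambda=\sup h/\bar h$ is positive, it is attained at some $z_0$. There
$\M h\ge\lambda\M\bar h\gtrsim\lambda\langle z_0\rangle^{3/2}$. Letting $\tau\to0$, and
arguing in the same way for $-h$, we get
\begin{equation}\label{sup}
|h|\lesssim\jz^{3/2}\|\M h\|_{1,3/2}.
\end{equation}

\step2 Schauder estimate.
The function $A=V^2+(z+U)^2$ is comparable to $\Theta^2$, and $\vartheta=V^2/A\in[0,1]$ is
bounded in $S^0$. The pair $\psi^\pm=E^\pm h$ solves the transmission problem
\[
\E\psi^\pm=0,\qquad\psi^-=\psi^+,\quad
\vartheta\psi^-_y-(1-\vartheta)\psi^+_y=\frac{\M h}A\quad\text{on }\Sigma_0 .
\]
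Freeze the coefficients in the variables $(Y,\xi)$, in which $\Sigma_0$ has slope
$O(\delta)$. On the decaying solutions with common trace $e^{ik\xi}$, the last boundary
operator acts as multiplication by $|k|(2Y)^{-1/2}(1+O(\delta))$, whatever
$\vartheta\in[0,1]$. So the complementing condition holds uniformly. By \cite{ADN}, the
local $\mathcal C^{2,1/2}$ norms of $\psi^\pm$ are then bounded by their suprema and the
$\mathcal C^{1,1/2}$ norm of the boundary datum on a larger patch. With \eqref{sup}, this
gives
\begin{equation}\label{apriori}
\|h\|_{2,3/2}\lesssim\|\M h\|_{1,3/2}.
\end{equation}
The identity $AN^+h=V^2(N^+h+N^-h)-\M h$ then bounds $U^2\|N^+h\|_{1,3/2}$.

\step3 Surjectivity.
The same barriers and the same proof give \eqref{apriori} for
$(1-\tau)\M+\tau\jz^2N^-$, uniformly in $0\le\tau\le1$. By the method of continuity, it
remains to solve $N^-h=w$ when $\|w\|_{1,-1/2}<\infty$. Let $W$ be the harmonic extension of
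$w$ to $\Omega^-\subset\RR^3$, and let $\psi=\int_0^yW\,dy$. Then $\E\psi=0$. As $\psi_y=W$
and $\psi_{zz}=-2\delta^{-2}yW_y$, the trace $h$ of $\psi$ has $\|h\|_{2,3/2}<\infty$. It
satisfies $N^-h=w$.
\end{proof}

\begin{proposition}[Uniform right inverse]\label{propinv}
For small $\delta$, $D\F(0)$ has a right inverse $\mathcal T:\mathcal Y\to X\times\RR^2$
with $\|\mathcal T\|\lesssim1$.
\end{proposition}

\begin{proof}
We have $D\F(0)(\mu,b,g)=\cL\mu-b-gz+O(|g|/U)$. Let $\|f\|_{\mathcal Y}\le1$. Solve
$\M\mu_1'=-f$ by Lemma \ref{lemM}, and put $k=\mathcal K\mu_1$. With a standard mollifier
$\varrho$ and a small $\lambda>0$, let
\[
k_\lambda(z)=\int k(z+\lambda\jz s)\varrho(s)\,ds .
\]
By \eqref{Kbound}, $\|k-k_\lambda\|_{\mathcal Y}\le C\lambda$, and $k_\lambda$ lies in a
bounded subset of $S^{3/2}$ which depends only on $\lambda$. Solve
$\cL_0\mu_2-b-gz=-k_\lambda$ by Lemma \ref{lemL0}. For fixed $\lambda$, Lemma \ref{lemL}
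gives
\[
\|D\F(0)(\mu_1+\mu_2,b,g)-f\|_{\mathcal Y}\le C\lambda+o(1).
\]
Fix $\lambda$ with $C\lambda\le\frac14$, and then take $\delta$ small. The map
$f\mapsto(\mu_1+\mu_2,b,g)$ is linear and uniformly bounded. A Neumann series turns it into
an exact right inverse.
\end{proof}

\section{Bifurcation of the self similar profile}\label{secbif}

\begin{proof}[Proof of Theorem \ref{thmmain}]\mbox{}

\step1 Fixed point.
Apply Lemma \ref{lemL0} to $f=-P$, and call the result $\Xi\in\mathcal S\times\RR^2$. By
\eqref{defg} and \eqref{defphi}, its last component is $g_*$. By Lemma \ref{lemF} and
Cauchy's estimate, $D^2\F$ is uniformly bounded on a fixed ball. So Lemmas \ref{lemF} and
\ref{lemL}(ii) give $\F(\Xi/L)=o(1/L)$. The map
\[
f\mapsto f-\F(\Xi/L+\mathcal Tf)
\]
has derivative $O(1/L)$ on the real ball $\|f\|_{\mathcal Y}\le1/L$, and is a contraction of
this ball. Its fixed point is $o(1/L)$. We obtain a real zero $(\mu,b,g)$ of $\F$ with
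$\|\mu\|_X\lesssim1/L$ and $g=(g_*+o(1))/L$. Then $a>0$, and Lemma \ref{lemred} applies with
$\gamma=g/U$. This exponent is positive and satisfies \eqref{gammadelta}.

\step2 Every small exponent occurs.
Fix a small $\delta_0$. For $\delta\in[\delta_0/2,\delta_0]$, run the construction with $t_0$
replaced by $t_0\delta/\delta_0$. No estimate is affected. In the variables $(y,z)$, the
domains and cut offs no longer depend on $\delta$, and the spaces only change by equivalent
norms. The parameter $\delta$ enters through $U$, $L$, the coefficient of $\E$ and the kernel
in Lemma \ref{lemwall}. Hence $\F$, $\mathcal T$ and the fixed point depend continuously on
$\delta$. By \eqref{gammadelta}, $\gamma$ takes the value
$\frac34g_*\delta_0/\sqrt{\log(1/\delta_0)}$ on this interval. These values cover an interval
$(0,\gamma_*)$. From now on $\delta$ is fixed.

\step3 Smoothness.
By \eqref{wbounds}, with constants independent of $\delta$,
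\begin{equation}\label{vpm}
v_-=z+O(\jz^{1/2}),\qquad v_+=z+U+O(\jz^{1/2}).
\end{equation}
So $v_-$ and $v_+$ have no common zero. The functions
\[
\Psi^-=\psi^-+zy-3m,\qquad\Psi^+=\psi^++(z+U)y-3m
\]
vanish on $\Sigma$, solve $\E\Psi^\pm=-3a'$, and have $\Psi^\pm_y=v_\pm$ on $\Sigma$.
Condition \eqref{bernoulli} prescribes the jump of $|\nabla\Psi|^2$. This is a two phase
Bernoulli problem. A displacement $e^{ikz}$ of the surface changes the traces of $\Psi^\pm$
by $-v_\pm e^{ikz}$. So the principal symbol of the linearized boundary condition is a non
zero multiple of $(v_-^2+v_+^2)|k|$.

Near a given point of $\Sigma$, take as a new coordinate a function $\Psi^\pm$ for which
$v_\pm\ne0$, and reflect the other side, as in \cite{KNS}. This gives a non linear elliptic
system with complementing boundary conditions on a half disc. Suppose that $a$ and $\Psi^\pm$
are $\mathcal C^{j,1/2}$, which holds for $j=2$. Then the interior datum $a'$ is
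$\mathcal C^{j-1,1/2}$ and the boundary datum $\Gamma$ is $\mathcal C^{j,1/2}$. Difference
quotients and the estimates of \cite{ADN} give $a,\Psi^\pm\in\mathcal C^{j+1,1/2}$. By
induction $\Sigma$ is smooth, and ${\bf V}^\pm$ are smooth up to $\Sigma$.

\step4 Strength of the sheet.
Let $\bar v=(v_-+v_+)/2$. Then \eqref{bernoulli} is the ode
\[
\bar v\,\Gamma'=(1-\gamma)\Gamma .
\]
By \eqref{vpm}, $\Gamma'\ne0$ on $[-U,0]$, and $\bar v\ne0$ outside $(-U,0)$. So $\Gamma(0)$
and $\Gamma(-U)$ are not zero. By the ode, $\Gamma$ does not vanish outside $(-U,0)$, and
$\Gamma'$ vanishes nowhere. Since $1/\bar v=1/z+O_\delta(|z|^{-3/2})$, we also get
\begin{equation}\label{strength}
|z|^\gamma\Gamma'(z)\to C_\pm\ne0\quad\text{as }z\to\pm\infty,\qquad
\|\Gamma'\|_{1,-\gamma}<\infty .
\end{equation}
Near $\pm\infty$, $a$ is a positive multiple of $z^2$ plus a function with finite norm
$\|\cdot\|_{2,3/2}$. Hence $\lambda^{-1}\Sigma$ converges to a double cone as
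$\lambda\to\infty$, in $\mathcal C^2_{\rm loc}$ away from the origin.

\step5 Decay and tail.
The curl of ${\bf V}$ is an azimuthal measure on $\Sigma$, with density of modulus
$|\Gamma'|(1+\sigma)^{-1/2}$. Because $\gamma>0$, its Biot--Savart integral $u_1$ converges
absolutely at infinity. For $|x|\ge1$, the parts $|x'|\le|x|/2$ and $|x'|\ge2|x|$ of $\Sigma$
contribute $O_\delta(|x|^{-\gamma})$. So does the remaining part. Indeed, after rescaling, it
is built from the gradient of a single layer potential with H\"older density on a
$\mathcal C^2$ surface, and such a gradient is bounded. The same argument applies for
$|x|\le1$. Thus $|u_1|\le C_\delta\jx^{-\gamma}$.

The field ${\bf V}-x-u_1$ is divergence free and curl free on $\RR^3$. It is
$O_\delta(\jx^{1/2})$, by the bounds $|\psi^\pm|\le C_\delta\jx^{5/2}$ and Schauder estimates.
By Liouville's theorem and axisymmetry, it is a constant $z_*{\bf e}_z$. Since \eqref{eqV} is
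invariant under translations,
\[
u(x)={\bf V}(x-z_*{\bf e}_z)-x=u_1(x-z_*{\bf e}_z)
\]
is a sheet profile. It satisfies (i) and the bound in (ii).

By \eqref{strength} and dominated convergence, $\lambda^\gamma u(\lambda\,\cdot)$ converges in
$L^2_{\rm loc}$ to the Biot--Savart field of the limiting cone, with density a non zero
multiple of $|z|^{-\gamma}$ on each nappe. This is (iii).

Finally, write $u=\nabla\Phi_u$ on each side. Up to a constant,
$p=(1-\gamma)\Phi_u-x\cdot u-|u|^2/2$, so $p=O_\delta(\jx^{1-\gamma})$. The divergence of
\eqref{selfsim} gives $-\Delta p=\pa_i\pa_j(u_iu_j)$ on $\RR^3$, and $u\otimes u\in L^\ell$ for
large finite $\ell$. So $p-(-\Delta)^{-1}\pa_i\pa_j(u_iu_j)$ is harmonic and sublinear, hence
constant. Subtracting this constant completes the proof of (ii). The blow up rate follows
from \eqref{ansatz}.
\end{proof}

\end{document}
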